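\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{conjecture}[mydef]{Conjecture}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{question}[mydef]{Question}
\newtheorem{hypothesis}[mydef]{Hypothesis}
\newtheorem{defin}[mydef]{Definition}
\newtheorem{remark}[mydef]{Remark}
\newtheorem{notation}[mydef]{Notation}
\newtheorem{fact}[mydef]{Fact}

\newcommand{\K}{\mathbf{K}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\lea}{\le_{\K}}
\newcommand{\gea}{\ge_{\K}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\gtp}{\operatorname{gtp}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\rest}{\upharpoonright}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\ba}{\bar{a}}
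\newcommand{\bb}{\bar{b}}
\newcommand{\bc}{\bar{c}}
\newcommand{\bd}{\bar{d}}
\newcommand{\be}{\bar{e}}

\title[Categoricity in AECs with intersections]{Shelah's categoricity conjecture in abstract elementary classes with intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah conjectured that an abstract elementary class (AEC) categorical in one cardinal at or above the Hanf number is categorical in all such cardinals. A recent example shows that this fails under the continuum hypothesis. For universal classes, Vasey and Hyttinen--Kangas have obtained transfers with larger thresholds.

We prove the conjecture in ZFC for all AECs with intersections, assuming neither amalgamation nor tameness. The proof derives unidimensionality from a single instance of categoricity, which may occur anywhere above the L\"owenheim--Skolem--Tarski number:

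\begin{thm}
Let $\K$ be an AEC with intersections and arbitrarily large models. If $\K$ is categorical in \emph{some} $\lambda > \LS(\K)$, then there is $\chi < \beth_{(2^{\LS(\K)})^+}$ such that $\K$ is categorical in \emph{all} $\lambda' \ge \min(\lambda, \chi)$.
\end{thm}

The bound on $\chi$ is optimal, and the result is new already for universal classes. We also show that the models of size at least $\min(\lambda,\chi)$ have amalgamation and that types over them are tame.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and history}

For an infinite cardinal $\kappa$, put $h(\kappa) := \beth_{(2^\kappa)^+}$. For an abstract elementary class (AEC) $\K$, put $H_1 := h(\LS(\K))$. This is the Hanf number: if $\K$ has a model of size $H_1$, it has arbitrarily large models. Shelah proposed that the same cardinal governs categoricity.

\begin{conjecture}[Shelah's categoricity conjecture, N.4.3 in \cite{She09}]\label{conj}
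If an AEC $\K$ is categorical in \emph{some} $\lambda \ge H_1$, then $\K$ is categorical in \emph{all} $\lambda' \ge H_1$.
\end{conjecture}

Two recent preprints of OpenAI have changed the status of this problem. The first \cite{OAI26a} proves in ZFC the \emph{eventual} form of the conjecture, where $H_1$ is replaced by some threshold depending only on $\LS(\K)$. The second \cite{OAI26b} gives a counterexample to Conjecture \ref{conj} under the continuum hypothesis.\footnote{A transfer at $H_1$ for arbitrary AECs had been claimed in \cite{Esp23}. See \cite{OAI26b} on the conflict between that claim and the counterexample.} What remains is:

\begin{question}\label{main-q}
Which AECs satisfy Conjecture \ref{conj}?
\end{question}

There are good answers in the presence of amalgamation. Vasey proved the conjecture for $\LS(\K)$-tame AECs with amalgamation and primes \cite[Corollary 10.9]{Vas17a}, and for all AECs with amalgamation under the weak generalized continuum hypothesis (WGCH) \cite{Vas19}.

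Without amalgamation, the best understood AECs are those in which every set generates a model. Following Baldwin and Shelah \cite{BS08}, we say that $\K$ \emph{has intersections} if in each $N \in \K$, every intersection of strong submodels of $N$ is a strong submodel of $N$. Examples are the universal classes, the multiuniversal classes of \cite{ABV19}, and Zilber's quasiminimal classes (see \cite{Vas18}). The following transfers are known.

\begin{fact}\label{known} \
\begin{enumerate}
\item\label{known-1} \cite[Theorem 7.3]{Vas17c}, \cite{ABV19} A universal or multiuniversal class categorical in some $\lambda \ge \beth_{H_1}$ is categorical in all $\lambda' \ge \beth_{H_1}$.
\item\label{known-2} \cite{HK18} A universal class $\K$ with arbitrarily large models which is categorical in some \emph{regular} $\lambda > \LS(\K)^+$ is categorical in all $\lambda' \ge \min(\lambda, h(\LS(\K)^+))$.
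\end{enumerate}
\end{fact}

Neither statement gives Conjecture \ref{conj}. In fact, the counterexample of \cite{OAI26b} is categorical in every cardinal from $h(\LS(\K)^+)$ on, so the gap left by (\ref{known-2}) is where the conjecture is known to fail for general AECs. Both proofs also use that Galois types are determined by their finite restrictions. This is special to the classes considered, since an AEC with intersections need not even be tame \cite{BS08}.

\subsection{Categoricity in classes with intersections}

We answer Question \ref{main-q} positively for every AEC with intersections.

\textbf{Theorem \ref{main-thm}.}
Let $\K$ be an AEC with intersections and arbitrarily large models. If $\K$ is categorical in \emph{some} $\lambda > \LS(\K)$, then there is $\chi < H_1$ such that $\K$ is categorical in \emph{all} $\lambda' \ge \min(\lambda,\chi)$.

The strategy is the one Vasey used inside a good frame in \cite{Vas17a}. Categoricity is converted into \emph{unidimensionality}: no type is orthogonal to a certain minimal type. This is a statement about small models, so it can be carried to other cardinals and converted back. We also take two devices from that paper. One is the maximal forking argument behind the existence of domination triples \cite[Section 3]{Vas17a}, which goes back to \cite{MS90} and here produces the minimal type. The other is the use of Shelah's conjugation property to show that weak orthogonality implies orthogonality \cite[Section 4]{Vas17a}.

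In our setting there is no good frame to start from, and no amalgamation or tameness with which to build one. We use instead \emph{exchangeable sets}, a strong form of indiscernible sets. We prove two results about them, neither of which needs categoricity. First, compatible isomorphisms between parts of two exchangeable sets always extend (Theorem \ref{ext-thm}). This gives the conjugation property, and it takes over the role of tameness. Second, a model generated by an infinite set that is exchangeable in a finitary sense has arbitrarily large extensions (Theorem \ref{stretch-thm}). This lets us place sets of size $\LS(\K)^+$ inside large models without naming their elements by constants, which is why we reach $H_1$ and not just $h(\LS(\K)^+)$.

\subsection{Hypotheses of the main theorem}

Each half of Theorem \ref{main-thm} fails for general AECs. The Hart--Shelah examples \cite{HS90, BK09} have amalgamation and arbitrarily large models, and they can be categorical in $\aleph_1$ without being categorical on a tail. The example of \cite{OAI26b} is categorical on a tail but not in $H_1$.

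Arbitrarily large models are clearly needed for the conclusion, and they exist automatically when $\lambda \ge H_1$. Nothing is assumed about the cofinality of $\lambda$ or about cardinal arithmetic. The bound $H_1$ cannot be lowered (Remark \ref{sharp}).

\subsection{Application: amalgamation and tameness}

Grossberg conjectured that categoricity in a large enough cardinal implies amalgamation for large models \cite[Conjecture 2.3]{Gro02}. Grossberg and VanDieren conjectured that, given amalgamation, it implies tameness \cite[Conjecture 1.5]{GV06}. For classes with intersections we obtain both conclusions, at the threshold of the main theorem:

\textbf{Corollary \ref{ap-cor}.}
Let $\K$, $\lambda$, $\chi$ be as in Theorem \ref{main-thm}. Then $\K_{\ge \min(\lambda,\chi)}$ has amalgamation and no maximal models, and Galois types over its members are determined by their restrictions to models of size at most $\LS(\K)$.

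\subsection{Notes}

Besides \cite{Vas17a}, the closest earlier work is that of Hyttinen and Kangas \cite{HK18}. The class $\K^\ast$ of Definition \ref{kstar-def} is theirs. They prove the analogs of Lemma \ref{em-lem} and Theorems \ref{sat-thm} and \ref{kstar-thm} for universal classes and regular $\lambda > \LS(\K)^+$, and the chain construction in Theorem \ref{sat-thm} follows theirs. As in their paper, the final description of the models by a dimension is that of Baldwin and Lachlan \cite{BL71}.

The idea of filling an independent cube by exchanging a generator with an element of the base is due to Bays, Hart, Hyttinen, Kes\"al\"a, and Kirby \cite{BHHKK14}, who used it for countable quasiminimal structures. The face by face correction in Lemma \ref{fill-lem} is patterned on Moore's proof that simplicial groups are Kan complexes (see \cite[Section 17]{May67}). Lemma \ref{indisc-lem} adapts Shelah's extraction of indiscernibles by nonsplitting \cite[Section I.2]{She90}.

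The proofs use only the basics of AECs and the two facts quoted in Section \ref{background-sec}. Standing assumptions are announced as a hypothesis at the start of each section.

\part{The main theorem}

\section{Background}\label{background-sec}

For the basics of AECs we refer to \cite{Bal09}. In particular, an AEC is closed under directed colimits of $\K$-embeddings. We identify a model with its universe, write $\|N\|$ for its size, and allow the empty structure. Juxtaposition denotes union or concatenation.

\subsection{Intersections}

\begin{defin}[\cite{BS08}]
For $N \in \K$ and $A \subseteq N$, let $\cl^N(A)$ be the intersection of all $M \lea N$ containing $A$. The AEC $\K$ \emph{has intersections} if $\cl^N(A) \lea N$ for all such $N$ and $A$.
\end{defin}

\begin{fact}[Propositions 2.14 and 2.18 in \cite{Vas17b}]\label{cl-fact}
Let $\K$ have intersections.
\begin{enumerate}
\item If $f : M \to N$ is a $\K$-embedding and $A \subseteq M$, then $f[\cl^M(A)] = \cl^N(f[A])$.
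\item (Finite character) $\cl^N(A)$ is the union of the models $\cl^N(A_0)$, for $A_0 \subseteq A$ finite.
\item\label{cl-3} $\gtp(\ba/A;N) = \gtp(\ba'/A;N')$ if and only if some isomorphism $\cl^N(A\ba) \cong \cl^{N'}(A\ba')$ fixes $A$ pointwise and sends $\ba$ to $\ba'$.
\end{enumerate}
\end{fact}

We use Fact \ref{cl-fact} without comment and drop the superscript from $\cl$. We write $\ba \equiv_A \ba'$ for the condition in (\ref{cl-3}), omitting $A$ if it is empty. ``Type'' means Galois type, and an isomorphism is \emph{over $A$} if it fixes $A$ pointwise.

Note that $\equiv_{\cl(A)}$ may be finer than $\equiv_A$. However, the type of $\ba b b'$ over the empty set determines whether $b \in \cl(\ba)$ and whether $b \equiv_{\cl(\ba)} b'$. Note also that over a set of size at most $\LS(\K)$ there are at most $2^{\LS(\K)}$ types of finite tuples.

\subsection{Indiscernibles}

By an \emph{indiscernible sequence} in a structure we mean an infinite, linearly ordered sequence of distinct finite tuples which is indiscernible for quantifier-free formulas.

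\begin{fact}[Shelah's presentation theorem and Morley's omitting types theorem, see Section I.1 of \cite{She09}]\label{pres-fact}
Let $\K$ be an AEC in the vocabulary $\tau$ with $\LS(\K) \le \kappa$. There are a vocabulary $\tau_1 \supseteq \tau$ of size at most $\kappa$ and a set $\Gamma$ of quantifier-free $\tau_1$-types such that the class $K_1$ of nonempty $\tau_1$-structures omitting $\Gamma$ has the following properties.
\begin{enumerate}
\item The $\tau$-reducts of the members of $K_1$ are the nonempty members of $\K$.
\item If $M_1 \subseteq N_1$ are in $K_1$, then $M_1 \rest \tau \lea N_1 \rest \tau$.
\item\label{pres-3} If $\K$ has a model of size at least $\mu$ for each $\mu < h(\kappa)$, then some member of $K_1$ contains an indiscernible sequence of elements, and $\K$ has arbitrarily large models.
\end{enumerate}
\end{fact}

We fix such a $K_1$, and indiscernibility always refers to $\tau_1$. A sequence indiscernible over $A$ in a member of $K_1$ can be \emph{stretched} along any infinite linear order $I$. That is, some member of $K_1$ is generated by $A$ and an $I$-indexed sequence whose increasing tuples have the same quantifier-free types over $A$ as the original ones. Sequences with the same quantifier-free $\tau_1$-type over $A$ generate isomorphic structures over $A$, so they have the same Galois type over $A$.

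\section{Exchangeable sets}

\begin{hypothesis}
$\K$ is an AEC with intersections.
\end{hypothesis}

For a family $\seq{a_x : x \in X}$ and $s \subseteq X$, we write $a_s$ for $\{a_x \mid x \in s\}$.

\begin{defin}
Let $\ba = \seq{a_x : x \in X}$ be a family of distinct elements of $N \in \K$, let $A \subseteq N$, and let $\Omega \subseteq X$.
\begin{enumerate}
\item $\ba$ is \emph{$\Omega$-exchangeable over $A$} if $a_x \equiv_{\cl(A a_s)} a_y$ whenever $s \subseteq X$, $s \setminus \Omega$ is finite, and $x, y \in X \setminus s$.
\item $\ba$ is \emph{weakly exchangeable over $A$} if it is $\emptyset$-exchangeable over $A$. It is then $\Omega$-exchangeable over $A$ for every finite $\Omega$.
\item $\ba$ is \emph{exchangeable over $A$} if it is $\Omega$-exchangeable over $A$ for every countable $\Omega$.
\end{enumerate}
We omit $A$ if it is empty. A subset of $N$ is regarded as a family indexed by itself.
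\end{defin}

\begin{remark}\label{indep-rmk}
If $X$ is an infinite weakly exchangeable set, then $x \notin \cl(X \setminus \{x\})$ for all $x \in X$. Otherwise $x \in \cl(s)$ for a finite $s \subseteq X \setminus \{x\}$, and no other element has the type of $x$ over $\cl(s)$.
\end{remark}

\subsection{Extending isomorphisms}

\begin{notation}\label{iso-not}
Until the end of the proof of Theorem \ref{ext-thm}, fix $\Omega \subseteq X$ and two families $\seq{a_x : x \in X}$ in $N$ and $\seq{a'_x : x \in X}$ in $N'$, both $\Omega$-exchangeable over $A \subseteq N \cap N'$. For $s \subseteq X$, let $N_s := \cl(A a_s)$ and $N'_s := \cl(A a'_s)$. Let $\Iso(s)$ be the set of isomorphisms $N_s \cong N'_s$ over $A$ which send $a_x$ to $a'_x$ for all $x \in s$.

For $f \in \Iso(s)$ and $t \subseteq s$, the restriction of $f$ to $N_t$ is in $\Iso(t)$, and we denote it by $f \rest t$. We call $f \in \Iso(s)$ and $g \in \Iso(t)$ \emph{compatible} if $f \rest (s \cap t) = g \rest (s \cap t)$.
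\end{notation}

The first lemma extends an isomorphism from the boundary of a $k$-dimensional cube to the whole cube, at the cost of $k$ elements of $\Omega$.

\begin{lem}\label{fill-lem}
Let $w = \{x_1, \ldots, x_k\} \subseteq X \setminus \Omega$ have size $k \ge 1$, and put $w_i := w \setminus \{x_i\}$. Let $T \subseteq T_0 \subseteq \Omega$ with $|T_0 \setminus T| = k$. If $f_i \in \Iso(w_i \cup T_0)$, $1 \le i \le k$, are pairwise compatible, then some $g \in \Iso(w \cup T)$ is compatible with all of them.
\end{lem}
\begin{proof}
Write $T_0 \setminus T = \{j_1, \ldots, j_k\}$ and $T_i := T_0 \setminus \{j_1, \ldots, j_i\}$. By induction on $i = 1, \ldots, k$ we find $g_i \in \Iso(w \cup T_i)$ compatible with $f_1, \ldots, f_i$. Then $g := g_k$ works.

At stage $i$, let $s := w_i \cup T_i$, so that
\[
s \cup \{j_i\} = w_i \cup T_{i-1}, \qquad s \cup \{x_i\} = w \cup T_i.
\]
By exchangeability there is $\sigma : N_{s \cup \{j_i\}} \cong N_{s \cup \{x_i\}}$ over $N_s$ sending $a_{j_i}$ to $a_{x_i}$. Let $\sigma'$ be such a map for the second family. If $i = 1$, let $g_1 := \sigma' \circ f_1 \circ \sigma^{-1}$.

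Let $i > 1$. Consider
\[
u := \left(g_{i-1} \rest (s \cup \{j_i\})\right)^{-1} \circ \left(f_i \rest (s \cup \{j_i\})\right).
\]
This is an automorphism of $N_{s \cup \{j_i\}}$ fixing $A a_s a_{j_i}$ pointwise. For $\ell < i$, both $g_{i-1}$ and $f_i$ agree with $f_\ell$ on $N_{(s \setminus \{x_\ell\}) \cup \{j_i\}}$, so $u$ is the identity on that model.

Let $u^\ast := \sigma \circ u \circ \sigma^{-1}$, an automorphism of $N_{w \cup T_i}$ fixing $A a_s a_{x_i}$ pointwise. It agrees with $u$ on $N_s$. For $\ell < i$ it is the identity on
\[
\sigma[N_{(s \setminus \{x_\ell\}) \cup \{j_i\}}] = N_{w_\ell \cup T_i}.
\]
Therefore $g_i := (g_{i-1} \rest (w \cup T_i)) \circ u^\ast$ agrees with $f_i$ on $N_s = N_{w_i \cup T_i}$, and with $f_\ell$ on $N_{w_\ell \cup T_i}$ for each $\ell < i$.
\end{proof}

\begin{lem}\label{skel-lem}
Assume either that $n < \omega$ and $|\Omega| = n(n+1)/2$, or that $n = \omega$ and $|\Omega| = \aleph_0$. Let $f_i \in \Iso(Y_i)$, $i \in I$, be a nonempty family of pairwise compatible maps with $\Omega \subseteq Y_i \subseteq X$. Then there are $g_w \in \Iso(w)$, for finite $w \subseteq X \setminus \Omega$ with $|w| \le n$, such that:
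\begin{enumerate}
\item $g_w \rest v = g_v$ whenever $v \subseteq w$.
\item $g_w = f_i \rest w$ whenever $w \subseteq Y_i$.
\end{enumerate}
In particular, if $n = \omega$ then some member of $\Iso(X \setminus \Omega)$ is compatible with every $f_i$.
\end{lem}
\begin{proof}
Choose $\Omega = \Omega_0 \supseteq \Omega_1 \supseteq \cdots$ with $|\Omega_{k-1} \setminus \Omega_k| = k$ for all finite $k$ with $1 \le k \le n$. By induction on $|w|$ we define $h_w \in \Iso(w \cup \Omega_{|w|})$ compatible with $h_v$ for all $v \subseteq w$.

If $w \subseteq Y_i$ for some $i$, let $h_w := f_i \rest (w \cup \Omega_{|w|})$. This does not depend on $i$, and the same clause applies to every subset of $w$. It covers the case $w = \emptyset$.

Otherwise let $k := |w| \ge 1$. For distinct $x, y \in w$, the maps $h_{w \setminus \{x\}}$ and $h_{w \setminus \{y\}}$ both agree with $h_{w \setminus \{x,y\}}$ on $(w \setminus \{x,y\}) \cup \Omega_{k-1}$, so they are compatible. Lemma \ref{fill-lem}, with $T_0 = \Omega_{k-1}$ and $T = \Omega_k$, gives $h_w$.

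Now put $g_w := h_w \rest w$. When $n = \omega$, the union of the $g_w$ is the required member of $\Iso(X \setminus \Omega)$, by finite character.
\end{proof}

When $\Omega$ is infinite, the elements that were used up can be recovered.

\begin{thm}[The extension theorem]\label{ext-thm}
In the setup of Notation \ref{iso-not}, assume that $|\Omega| = \aleph_0$. Let $f_i \in \Iso(Y_i)$, $i \in I$, be a nonempty family of pairwise compatible maps with $\Omega \subseteq Y_i \subseteq X$. Then some $g \in \Iso(X)$ extends every $f_i$.
\end{thm}
\begin{proof}
Partition $\Omega$ into infinite sets $\Omega^m$, $m < \omega$. Both families are $\Omega^m$-exchangeable over $A$. By induction on $m$, choose $g^m \in \Iso(X \setminus \Omega^m)$ compatible with every $f_i$ and, if $m > 0$, with $g^{m-1}$. This is possible by Lemma \ref{skel-lem}, because $\Omega^m$ is contained in each $Y_i$ and in $X \setminus \Omega^{m-1}$.

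A finite $w \subseteq X$ is disjoint from $\Omega^m$ for all large $m$. So $g^m \rest w$ is eventually defined and eventually constant, say with value $g_w$. These maps cohere, and $g_w = f_i \rest w$ if $w \subseteq Y_i$. Let $g$ be their union.
\end{proof}

\begin{cor}\label{perm-cor}
Let $X$ be an uncountable exchangeable set, let $Z \subseteq X$, and let $\pi$ be a permutation of $X$ fixing $Z$ pointwise. Then $\pi$ extends to an automorphism of $\cl(X)$ over $\cl(Z)$.
\end{cor}
\begin{proof}
Suppose first that the set $Y$ of fixed points of $\pi$ is infinite. Apply Theorem \ref{ext-thm} to the families $\seq{x : x \in X}$ and $\seq{\pi(x) : x \in X}$ and to the identity map of $\cl(Y)$.

In general, take a countably infinite $S \subseteq X$ with $\pi[S] = S$. Then $\pi$ is the product of a permutation supported on $S$ and one supported on $X \setminus S$, both fixing $Z$ pointwise. The first case applies to each factor.
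\end{proof}

\subsection{Extending models}

\begin{thm}\label{stretch-thm}
Let $N \in \K$, let $C \subseteq N$ be countable, and let $B \subseteq N$ be infinite and weakly exchangeable over every finite subset of $C$. Then $\cl(CB)$ has arbitrarily large extensions in $\K$.
\end{thm}
\begin{proof}
We find an extension of $\cl(CB)$ containing some $b \notin B$ such that $B \cup \{b\}$ is weakly exchangeable over every finite subset of $C$. This suffices: the hypothesis on $B$ is preserved under unions of chains, so the step can be repeated transfinitely.

Write $C$ as an increasing union of finite sets $C_n$. Choose $j_n \in B$ and $\Omega^n \subseteq B \setminus \{j_n\}$ with $|\Omega^n| = (n+1)(n+2)/2$, so that the sets $\Omega^n \cup \{j_n\}$ are pairwise disjoint. Let $W_n$ consist of the $w \subseteq B$ of size at most $n$ that are disjoint from $\Omega^m \cup \{j_m\}$ for all $m \ge n$. The $W_n$ increase, and every finite subset of $B$ is in one of them.

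Fix $n$, and consider two families indexed by $B \setminus \{j_{n+1}\}$. The first is the identity, and the second differs from it only in having $j_{n+1}$ in place of $j_n$. Apply Lemma \ref{skel-lem} over $C_n$, with $n+1$ and $\Omega^n$ for $n$ and $\Omega$, to the identity map in $\Iso(B \setminus \{j_n, j_{n+1}\})$. For $w \in W_n$, the map attached to $w \cup \{j_n\}$ is an isomorphism
\[
f^n_w : \cl(C_n w j_n) \cong \cl(C_n w j_{n+1})
\]
over $\cl(C_n w)$ sending $j_n$ to $j_{n+1}$. Moreover $f^n_v \subseteq f^n_w$ if $v \subseteq w$.

The pairs $(n,w)$ with $w \in W_n$, ordered coordinatewise, form a directed set. Attach the model $\cl(C_n w j_n)$ to $(n,w)$. For $(n,w) \le (n',w')$, the composition $f^{n'-1}_w \circ \cdots \circ f^n_w$ (the inclusion if $n = n'$) is a $\K$-embedding of $\cl(C_n w j_n)$ into $\cl(C_{n'} w' j_{n'})$. These embeddings form a directed system, since each $f^m_w$ increases with $w$. Let $N'$ be the colimit.

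The embeddings are the identity on the models $\cl(C_n w)$, whose directed union is $\cl(CB)$. So we may assume that $\cl(CB) \lea N'$. The elements $j_n$ all have the same image $b \in N'$, and $b \equiv_{C_n w} j_n$ whenever $w \in W_n$. Since $j_n \in B \setminus w$, it follows that $b \notin B$ and that $B \cup \{b\}$ is weakly exchangeable over every finite subset of $C$.
\end{proof}

\section{Skeletons and saturation}

\begin{hypothesis}\label{main-hyp}
$\K$ is an AEC with intersections and arbitrarily large models, $\kappa := \LS(\K)$, and $\K$ is categorical in $\lambda > \kappa$.
\end{hypothesis}

We begin with two standard consequences of categoricity.

\begin{lem}\label{em-lem}
Let $N \in \K_\lambda$.
\begin{enumerate}
\item\label{em-1} For any $A \subseteq N$, the finite tuples of $N$ realize at most $|A| + \kappa$ types over $A$.
\item\label{em-2} $N$ has an expansion in $K_1$ with the following property. If $A \subseteq N$, $|A| \le \kappa$, and $\theta > \kappa$ is regular, then any set of $\theta$ finite tuples contains a sequence of length $\theta$ that is indiscernible over $A$.
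\end{enumerate}
\end{lem}
\begin{proof}
By Fact \ref{pres-fact} and categoricity, $N$ has an expansion in $K_1$ generated by an indiscernible sequence $\seq{a_i : i < \lambda}$. Given $A$, choose $J \subseteq \lambda$ with $|J| \le |A| + \kappa$ such that $A$ lies in the $\tau_1$-structure generated by $a_J$.

The type of a finite tuple over $A$ is determined by a tuple of terms and the order type of a finite tuple of ordinals over $J$. This gives (\ref{em-1}).

For (\ref{em-2}), we may assume that the tuples are $\bar{t}(a_{i(\alpha,1)}, \ldots, a_{i(\alpha,n)})$ for $\alpha < \theta$, with a fixed tuple of terms $\bar{t}$ and $i(\alpha,1) < \cdots < i(\alpha,n)$. After thinning, each function $\alpha \mapsto i(\alpha,\ell)$ is constant or strictly increasing. Add the constant values to $J$. Each increasing coordinate $\ell$ has a supremum $\delta_\ell$ of cofinality $\theta$; add these to $J$ as well. Thin once more so that, for each increasing coordinate $\ell$, the ordinal $i(\beta,\ell)$ exceeds every ordinal below $\delta_\ell$ that is in $J$ or has the form $i(\alpha,m)$ with $\alpha < \beta$. The tuples of indices are now order indiscernible over $J$, as needed.
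\end{proof}

\begin{lem}\label{swap-lem}
Let $\seq{\bb_i : i \in L}$ be an indiscernible sequence in a member of $K_1$. If $s \subseteq L$ is countable and $x, y \in L \setminus s$, then $\bb_x \equiv_{\cl(\bb_s)} \bb_y$. In particular, an indiscernible sequence of elements is exchangeable.
\end{lem}
\begin{proof}
Say $x < y$. The conclusion depends only on the order type of $(s,x,y)$, so we may check it on any configuration of that order type in any stretching of the sequence.

Let $\sigma \le \kappa$ be least with $2^\sigma > \kappa$. Order the tree ${}^{\le \sigma}2$ lexicographically, placing each node between its left and its right extensions. Keep the nodes of length less than $\sigma$, of which there are at most $\kappa$, and a set $P$ of $\kappa^+$ nodes of length $\sigma$. Replace each short node by a copy of $\mathbb{Q}$, and add a copy of $\mathbb{Q}$ at each end. Let $J$ be the union of these copies. Extend $J \cup P$ to a linear order of size $\lambda$ and stretch the sequence along it.

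By Lemma \ref{em-lem}(\ref{em-1}), there are $x' < y'$ in $P$ with $\bb_{x'} \equiv_{\cl(\bb_J)} \bb_{y'}$. The set $J$ contains copies of $\mathbb{Q}$ below $x'$, between $x'$ and $y'$, and above $y'$. Hence $(s',x',y')$ has the order type of $(s,x,y)$ for some $s' \subseteq J$.
\end{proof}

\begin{defin}
A \emph{skeleton} of $N \in \K_\lambda$ is an exchangeable set $X \subseteq N$ with $N = \cl(X)$. Necessarily $|X| = \lambda$.
\end{defin}

\begin{cor}\label{skel-cor}
Every $N \in \K_\lambda$ has a skeleton. Every subset of $N$ of regular size $\theta > \kappa$ has an exchangeable subset of size $\theta$.
\end{cor}
\begin{proof}
By Lemma \ref{swap-lem}, an indiscernible sequence of $\lambda$ elements is a skeleton of its closure. That closure has size $\lambda$, so it is isomorphic to $N$. The second statement follows from Lemmas \ref{em-lem}(\ref{em-2}) and \ref{swap-lem}.
\end{proof}

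Without amalgamation, the useful form of saturation is relative to extensions. For singular $\lambda$ a chain of length $\lambda$ does not take care of every parameter set of size $\kappa$, but by Corollary \ref{perm-cor} it is enough to take care of one.

\begin{thm}\label{sat-thm}
Let $N \lea N'$ with $N \in \K_\lambda$, and let $A \subseteq N$ have size at most $\kappa$. For every finite $\bc \in N'$ there is $\bc' \in N$ with $\bc' \equiv_A \bc$.
\end{thm}
\begin{proof}
Call $N$ \emph{closed over $A \subseteq N$} if every type over $A$ of a finite tuple from an extension of $N$ is realized in $N$. This is preserved when $N$ is extended or $A$ is shrunk.

If $N \in \K_\lambda$ and $|A| < \lambda$, then some extension of $N$ of size $\lambda$ is closed over $A$. Otherwise we could build a chain in $\K_\lambda$ of length $(|A| + \kappa)^+ \le \lambda$ realizing a new type over $A$ at each successor step, and its union would contradict Lemma \ref{em-lem}(\ref{em-1}).

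Build an increasing continuous chain $\seq{N_i : i < \lambda}$ in $\K_\lambda$, with enumerations $N_i = \{c_{i,k} \mid k < \lambda\}$, such that $N_{i+1}$ is closed over
\[
M_i := \cl(\{c_{j,k} \mid j, k < i\}).
\]
The union $N^\ast$ has size $\lambda$, equals $\bigcup_{i<\lambda} M_i$, and is closed over every $M_i$. Let $X$ be a skeleton of $N^\ast$. An increasing union of sets of size less than $\kappa$ has size at most $\kappa$, so some $M_i$ contains a set $J \subseteq X$ of size $\kappa$. Thus $N^\ast$ is closed over $\cl(J)$.

By Corollary \ref{perm-cor}, automorphisms of $N^\ast$ carry $J$ to every other subset of $X$ of size $\kappa$. So $N^\ast$ is closed over each of its subsets of size at most $\kappa$. By categoricity, the same is true of $N$.
\end{proof}

\section{Forking and minimal types}

\begin{hypothesis}\label{local-hyp}
Hypothesis \ref{main-hyp} holds, $\C \in \K_\lambda$, $X$ is a skeleton of $\C$, and $\Omega \subseteq X$ is countably infinite. All models are strong submodels of $\C$, and all tuples are finite tuples from $\C$.
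\end{hypothesis}

We use the skeleton to define a forking notion on the countably generated models.

\begin{defin} \
\begin{enumerate}
\item A model is \emph{small} if it is the closure of a countable set. A \emph{base} is a model of the form $\cl(\Omega \bd)$.
\item A set $Y \subseteq X$ is \emph{free from} $A \subseteq \C$ if $A \subseteq \cl(X \setminus Y)$.
\item Let $M \lea M'$ be small. The type $\gtp(\bc/M')$ \emph{does not fork over $M$} if it is realized in $\cl(MY)$ for some finite $Y \subseteq X$ that is free from $M'$.
\end{enumerate}
\end{defin}

Nonforking is preserved when $M$ is increased or $M'$ is decreased.

\begin{remark}\label{move-rmk}
A witness $Y$ to nonforking can be moved. There is a countable $Z \subseteq X \setminus Y$ with $M' \subseteq \cl(Z)$, and by Corollary \ref{perm-cor} any subset of $X \setminus Z$ of the same size as $Y$ is again a witness. In particular, we may take $Y$ disjoint from any given countable set.
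\end{remark}

\begin{lem}[The conjugation property]\label{conj-lem}
Let $M$ be a base and let $Y \subseteq X$ be countable.
\begin{enumerate}
\item\label{conj-1} If $Y$ is free from $M\bc$, then some automorphism of $\C$ fixes $\bc$ and maps $M$ onto $\cl(MY)$.
\item\label{conj-2} If $Y$ is free from $M\bc\bc'$ and $\bc \equiv_M \bc'$, then $\bc \equiv_{\cl(MY)} \bc'$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $M = \cl(\Omega\bd)$. By Remark \ref{indep-rmk}, $Y \cap \Omega = \emptyset$. Choose a finite $Z \subseteq X \setminus Y$ with $\bc\bd \in \cl(Z)$. Some permutation of $X$ fixes $Z$ pointwise and maps $\Omega$ onto $\Omega \cup Y$. Extending it by Corollary \ref{perm-cor} gives (\ref{conj-1}). For (\ref{conj-2}), apply (\ref{conj-1}) to $\bc\bc'$.
\end{proof}

\begin{lem}\label{fork-lem} \
\begin{enumerate}
\item (Existence) If $M'$ is small, then $\gtp(\bc/M')$ does not fork over $M'$.
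\item (Local character) If $M'$ is the union of an increasing chain $\seq{M_k : k < \omega}$ of small models, then $\gtp(\bc/M')$ does not fork over some $M_k$.
\end{enumerate}
Now let $M$ be a base and let $M' \gea M$ be small.
\begin{enumerate}\setcounter{enumi}{2}
\item (Disjointness) If $Y \subseteq X$ is finite and free from $M'$, then $\cl(MY) \cap M' = M$.
\item (Homogeneity) If $\bc \equiv_M \bc'$, then for every $\be$ there is $\be'$ with $\bc\be \equiv_M \bc'\be'$.
\item (Invariance) If $\bc\be \equiv_M \bc'\be'$ and $\gtp(\bc/\cl(M\be))$ does not fork over $M$, then neither does $\gtp(\bc'/\cl(M\be'))$.
\item (Uniqueness) If $\bc \equiv_M \bc'$ and neither $\gtp(\bc/M')$ nor $\gtp(\bc'/M')$ forks over $M$, then $\bc \equiv_{M'} \bc'$.
\end{enumerate}
\end{lem}
\begin{proof} \
\begin{enumerate}
\item Take a countable $Z \subseteq X$ with $M' \subseteq \cl(Z)$. The model $\cl(M' \cup (X \setminus Z))$ has size $\lambda$, so it realizes $\gtp(\bc/M')$ by Theorem \ref{sat-thm}. Now use finite character.

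\item By existence and finite character.

\item Write $M = \cl(\Omega\bd)$ and let $c \in \cl(MY) \cap M'$. Choose a finite $\Omega_0 \subseteq \Omega$ with $c \in \cl(\Omega_0 \bd Y)$, and a finite $Z \subseteq X \setminus Y$ with $\Omega_0 \bd c \subseteq \cl(Z)$. By Corollary \ref{perm-cor}, some automorphism $g$ of $\C$ over $\cl(Z)$ maps $Y$ into $\Omega$. Then $c = g(c) \in \cl(\Omega_0 \bd\, g[Y]) \subseteq M$.

\item By existence and Remark \ref{move-rmk}, we may assume that $\be \in \cl(M \bc Y)$ with $Y$ finite and free from $M\bc\bc'$. Lemma \ref{conj-lem}(\ref{conj-2}) gives an isomorphism $\cl(MY\bc) \cong \cl(MY\bc')$ over $M$ sending $\bc$ to $\bc'$. Let $\be'$ be the image of $\be$.

\item Let $\bc_0 \in \cl(MY)$ realize $\gtp(\bc/\cl(M\be))$, with $Y$ finite and free from $M\bc\be\bc'\be'$. By Lemma \ref{conj-lem}(\ref{conj-2}), $\bc_0\bc\be \equiv_M \bc_0\bc'\be'$. So $\bc_0$ also realizes $\gtp(\bc'/\cl(M\be'))$.

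\item Take a countable $Z$ with $\Omega \subseteq Z \subseteq X$ and $M' \subseteq \cl(Z)$. We may assume that $\bc, \bc' \in \cl(MY)$ for a finite $Y \subseteq X \setminus Z$. Choose a tuple $\be$ from $Z$ such that the base $M_1 := \cl(\Omega\be)$ contains $M$.

We first show that $\bc \equiv_{M_1} \bc'$. By existence, there are a finite $Y' \subseteq X \setminus (Z \cup Y)$ and $\be' \in \cl(MY')$ with $\be' \equiv_M \be$. As $Y'$ is free from $M\bc\bc'$, Lemma \ref{conj-lem}(\ref{conj-2}) gives $\bc \equiv_{\cl(M\be')} \bc'$. As $Y$ is free from $M\be\be'$, it also gives $\bc\bc'\be' \equiv_M \bc\bc'\be$. Hence $\bc$ and $\bc'$ have the same type over $\cl(M\be) = M_1$.

Finally, $Z \setminus (\Omega\be)$ is free from $M_1\bc\bc'$. One more application of Lemma \ref{conj-lem}(\ref{conj-2}) gives $\bc \equiv_{\cl(Z)} \bc'$. \qedhere
\end{enumerate}
\end{proof}

We obtain a minimal type by letting one element fork for as long as it can without becoming algebraic.

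\begin{lem}\label{min-lem}
There are a base $M$ and a type $p$ of an element over $M$ with the following property. For every small $M' \gea M$, $p$ is realized in $\C \setminus M'$, and all its realizations there have the same type over $M'$.
\end{lem}
\begin{proof}
Fix $b \in X \setminus \Omega$, so $b \notin \cl(\Omega)$. There is a base $M$ with $b \notin M$ such that:
\begin{quote}
$(\ast)$ For every base $M' \gea M$ with $b \notin M'$, $\gtp(b/M')$ does not fork over $M$.
\end{quote}
Otherwise we could build an increasing chain of bases $M_k$, $k < \omega$, none containing $b$, such that $\gtp(b/M_{k+1})$ forks over $M_k$. This would contradict local character.

Let $p := \gtp(b/M)$. By homogeneity and invariance, $(\ast)$ holds with $b$ replaced by any realization of $p$.

Let $M' \gea M$ be small. By existence and Remark \ref{move-rmk}, $p$ is realized in $\cl(MY)$ for some finite $Y$ free from $M'$. By disjointness, this realization is not in $M'$.

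Now let $b_1, b_2 \notin M'$ realize $p$. Write $M'$ as the union of an increasing chain of bases $M_k \gea M$. By local character, there is $k$ such that neither $\gtp(b_1/M')$ nor $\gtp(b_2/M')$ forks over $M_k$. By $(\ast)$ and uniqueness, $b_1 \equiv_{M_k} b_2$. By uniqueness again, $b_1 \equiv_{M'} b_2$.
\end{proof}

\section{Orthogonality and unidimensionality}

\begin{hypothesis}
Hypothesis \ref{local-hyp} holds, and $M$ and $p$ are as in Lemma \ref{min-lem}.
\end{hypothesis}

We write $p(N)$ for the set of realizations of $p$ in $N$.

\begin{lem}\label{pregeom-lem}
The operator $A \mapsto \cl(MA) \cap p(\C)$ is a pregeometry on $p(\C)$.
\end{lem}
\begin{proof}
Only exchange needs proof, and by finite character it suffices to prove it over a base $M' \gea M$. Call a pair $(b_1,b_2)$ from $p(\C)$ \emph{generic} if $b_1 \notin M'$ and $b_2 \notin \cl(M'b_1)$. We have to show that the reverse of a generic pair is generic.

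Any two generic pairs $(b_1,b_2)$ and $(c_1,c_2)$ have the same type over $M'$. Indeed, $b_1 \equiv_{M'} c_1$ by Lemma \ref{min-lem}. By homogeneity, there is $c$ with $b_1b_2 \equiv_{M'} c_1c$. By Lemma \ref{min-lem} again, $c \equiv_{\cl(M'c_1)} c_2$.

So one example suffices. Take a countable $Z \subseteq X$ with $M' \subseteq \cl(Z)$, disjoint finite sets $Y_1, Y_2 \subseteq X \setminus Z$, and realizations $b_\ell \in \cl(MY_\ell)$ of $p$. By disjointness, $b_2 \notin \cl(M'b_1)$ and $b_1 \notin \cl(M'b_2)$.
\end{proof}

In the next definition, $(c, M', \cl(M'c))$ plays the role that a domination triple has in \cite{Vas17a}.

\begin{defin}
Let $M' \gea M$ be a base and let $c \notin M'$.
\begin{enumerate}
\item $c$ is \emph{weakly orthogonal to $p$ over $M'$} if $p$ has no realization in $\cl(M'c) \setminus M'$.
\item $c$ is \emph{orthogonal to $p$ over $M'$} if $p$ has no realization in $\cl(M'Yc) \setminus \cl(M'Y)$, for any finite $Y \subseteq X$ free from $M'c$.
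\end{enumerate}
\end{defin}

\begin{lem}\label{perp-lem}
If $c$ is weakly orthogonal to $p$ over $M'$, then $c$ is orthogonal to $p$ over $M'$.
\end{lem}
\begin{proof}
Suppose that $Y$ is finite and free from $M'c$, and that $b \in \cl(M'Yc) \setminus \cl(M'Y)$ realizes $p$. Choose a realization $b_0 \in \cl(MY')$ of $p$, where $Y'$ is finite, disjoint from $Y$, and free from $M'$. By disjointness $b_0 \notin \cl(M'Y)$, so $b \equiv_{\cl(M'Y)} b_0$ by Lemma \ref{min-lem}.

The set $Y$ is free from $M'cb_0$. By Lemma \ref{conj-lem}(\ref{conj-1}), some automorphism $g$ of $\C$ fixes $c$ and $b_0$ and maps $\cl(M'Y)$ onto $M'$. Then $g(b) \in \cl(M'c) \setminus M'$. Moreover $g(b) \equiv_{M'} b_0$, so $g(b)$ realizes $p$.
\end{proof}

\begin{lem}[Unidimensionality]\label{unidim-lem}
If $M' \gea M$ is a base, then no $c \notin M'$ is weakly orthogonal to $p$ over $M'$.
\end{lem}
\begin{proof}
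Suppose that $c$ is a counterexample. Take a countable $Z \subseteq X$ with $M' \subseteq \cl(Z)$. By existence and Remark \ref{move-rmk}, there are pairwise disjoint finite sets $Y_i \subseteq X \setminus Z$ and elements $c_i \in \cl(M'Y_i)$ with $c_i \equiv_{M'} c$, for $i < \lambda$. By disjointness the $c_i$ are distinct. Weak orthogonality depends only on the type over $M'$, so by Lemma \ref{perp-lem} each $c_i$ is orthogonal to $p$ over $M'$.

The model generated by $M'$ and the $c_i$ has size $\lambda$. By Lemma \ref{min-lem} and Theorem \ref{sat-thm}, it contains a realization $b \notin M'$ of $p$. Fix a finite $S \subseteq \lambda$ with $b \in \cl(M'c_S)$. For $T \subseteq S$, put $Y_T := \bigcup_{i \in T} Y_i$.

Let $T \subseteq S$ be minimal with $b \in \cl(M'Y_T)$. It is nonempty, so pick $k \in T$. Disjointness over the base $\cl(M'Y_{T \setminus \{k\}})$ shows that $b \notin \cl(M'Y_{S \setminus \{k\}})$. On the other hand, $b \in \cl(M'Y_{S \setminus \{k\}}c_k)$, and $Y_{S \setminus \{k\}}$ is free from $M'c_k$. So $c_k$ is not orthogonal to $p$ over $M'$, a contradiction.
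\end{proof}

The next statement collects what we need from the last two sections. Its conclusions do not refer to the skeleton.

\begin{thm}\label{local-thm}
Assume Hypothesis \ref{main-hyp} and let $\C \in \K_\lambda$. There are a small $M \lea \C$ and a type $p$ over $M$ such that:
\begin{enumerate}
\item\label{local-1} If $M \lea M' \lea \C$ and $M'$ is small, then all members of $p(\C) \setminus M'$ have the same type over $M'$.
\item\label{local-2} Closure over $M$ induces a pregeometry of infinite dimension on $p(\C)$.
\item\label{local-3} For every $c \in \C$ there is a finite tuple $\bb$ from $p(\C)$ with $\cl(Mc) = \cl(M\bb)$.
\end{enumerate}
\end{thm}
\begin{proof}
Lemmas \ref{min-lem} and \ref{pregeom-lem} give (\ref{local-1}) and (\ref{local-2}). For (\ref{local-3}), let $M_0 := M$. As long as $c \notin M_k$, use Lemma \ref{unidim-lem} to pick a realization $b_k \in \cl(M_kc) \setminus M_k$ of $p$, and let $M_{k+1} := \cl(M_kb_k)$. All these models lie in $\cl(Mc)$, so it is enough to see that the process stops.

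If it does not, let $M_\omega := \bigcup_{k<\omega} M_k$. By local character, there are $k < \omega$, a finite $Y$ free from $M_\omega$, and $c' \in \cl(M_kY)$ with $c' \equiv_{M_\omega} c$. Then $b_k \in \cl(M_kc')$. So $b_k \in \cl(M_kY) \cap M_\omega = M_k$ by disjointness, a contradiction.
\end{proof}

\section{Transferring unidimensionality}

\begin{hypothesis}
Hypothesis \ref{main-hyp} holds.
\end{hypothesis}

We now leave the model of size $\lambda$. The instances of Theorem \ref{local-thm} that we need concern finitely many elements over one fixed small model. They therefore hold in every model that realizes the right types over it.

\begin{defin}\label{std-def}
Let $N \in \K$ and let $\Omega \subseteq N$ be countably infinite. We say that $N$ is \emph{standard over $\Omega$} if there is $\C \in \K_\lambda$ such that:
\begin{enumerate}
\item\label{std-1} $\cl^N(\Omega) \lea \C$, and $\Omega$ is contained in a skeleton of $\C$.
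\item Every type over $\cl^N(\Omega)$ of a finite tuple from $N$ is realized in $\C$.
\end{enumerate}
When we call several models standard over the same $\Omega$, it is understood that $\cl(\Omega)$ is the same model in all of them.
\end{defin}

\begin{remark}\label{std-rmk}
By Theorem \ref{ext-thm}, any two models $\C$ satisfying (\ref{std-1}) are isomorphic over $\cl(\Omega)$. By Theorem \ref{sat-thm}, every extension of such a $\C$ is standard over $\Omega$, and hence so is every strong submodel of it containing $\Omega$. There are arbitrarily large such extensions, since every model of size at least $\lambda$ contains a strong copy of $\C$.
\end{remark}

\begin{lem}\label{std-lem}
Suppose that some model is standard over $\Omega$. Then there are a small $M \lea \cl(\Omega)$, a type $p$ over $M$, and a countably infinite $B_0 \subseteq p(\cl(\Omega))$ such that for every $N$ standard over $\Omega$:
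\begin{enumerate}
\item Closure over $M$ induces a pregeometry on $p(N)$, in which $B_0$ is independent.
\item If $M \lea N_0 \lea N$ and $B$ is a basis of $p(N_0)$, then $N_0 = \cl(MB)$.
\item Every independent set $B$ with $B_0 \subseteq B \subseteq p(N)$ is $B_0$-exchangeable over $M$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\C$ be as in Definition \ref{std-def}, with skeleton $X \supseteq \Omega$. Take $M$ and $p$ from Theorem \ref{local-thm}, and a countably infinite independent $B_0 \subseteq p(\C)$. There is a countably infinite $\Omega' \subseteq X$ with $MB_0 \subseteq \cl(\Omega')$. By Corollary \ref{perm-cor}, an automorphism of $\C$ maps $\Omega'$ onto $\Omega$. Applying it to $M$, $p$, and $B_0$, we may assume that $MB_0 \subseteq \cl(\Omega)$.

For each finite $\bc \in N$, there is a $\K$-embedding of $\cl(\Omega\bc)$ into $\C$ over $\cl(\Omega)$. So the first two statements follow from parts (\ref{local-2}) and (\ref{local-3}) of Theorem \ref{local-thm}.

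For the third, let $s \subseteq B$ with $s \setminus B_0$ finite, and let $x, y \in B \setminus s$. Let $\bc$ list $(s \setminus B_0) \cup \{x,y\}$. After embedding, $x$ and $y$ are realizations of $p$ outside the small model $\cl(Ms)$, so Theorem \ref{local-thm}(\ref{local-1}) applies.
\end{proof}

\begin{lem}\label{iso-lem}
Let $N_0$, $N_1$, $N_2$ be standard over $\Omega$, with $N_0 \lea N_1$ and $N_0 \lea N_2$.
\begin{enumerate}
\item\label{iso-1} If $\|N_1\| = \|N_2\| > \|N_0\| + \kappa$, then $N_1$ and $N_2$ are isomorphic over $N_0$.
\item\label{iso-2} If $\|N_2\| > \|N_1\| + \kappa$, then there is a $\K$-embedding of $N_1$ into $N_2$ over $N_0$.
\end{enumerate}
In particular, a model standard over $\Omega$ has arbitrarily large extensions.
\end{lem}
\begin{proof}
Use the notation of Lemma \ref{std-lem}. Extend $B_0$ to a basis $B$ of $p(N_0)$, and extend $B$ to a basis $B_\ell$ of $p(N_\ell)$ for $\ell = 1,2$. We have $N_0 = \cl(MB)$ and $N_\ell = \cl(MB_\ell)$. By the assumption on sizes, there is an injection $\pi : B_1 \to B_2$ fixing $B$ pointwise, which in case (\ref{iso-1}) can be taken onto.

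The families $\seq{x : x \in B_1}$ and $\seq{\pi(x) : x \in B_1}$ are $B_0$-exchangeable over $M$. By Theorem \ref{ext-thm}, the identity map of $N_0$ extends to an isomorphism $N_1 \cong \cl(M\pi[B_1])$. This proves (\ref{iso-1}) and (\ref{iso-2}).

For the last sentence, use (\ref{iso-2}) with $N_0 = \cl(\Omega)$ and Remark \ref{std-rmk}.
\end{proof}

It remains to find out which models are standard.

\begin{defin}\label{kstar-def}
$\K^\ast$ is the class of all $N \in \K_{>\kappa}$ that have an extension in $\K_{\ge \lambda}$.
\end{defin}

\begin{lem}\label{crit-lem}
Let $N \in \K$ and let $B \subseteq N$ be exchangeable. Assume that for every countable $C \subseteq N$ there is $B' \subseteq B$ of size $\kappa^+$ with $\cl(CB') \in \K^\ast$. Then $N \in \K^\ast$, and $N$ is standard over every countably infinite $\Omega \subseteq B$.
\end{lem}
\begin{proof}
Let $\bc \in N$ be finite, let $C := \Omega\bc$, and let $B'$ be as in the assumption. Then $\cl(CB')$ has an extension of size $\lambda$. By Lemma \ref{em-lem}(\ref{em-2}), in an expansion of that extension, $B' \setminus \Omega$ contains a sequence of length $\kappa^+$ indiscernible over $\cl(C)$. Stretch it over $\cl(C)$ to a sequence $\seq{b_i : i < \lambda}$ in some $N' \gea \cl(C)$. Let $X := \Omega \cup \{b_i \mid i < \lambda\}$.

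Each countable subset of $\lambda$ has the order type of a subset of $\kappa^+$. So each countable subset of $X$, suitably enumerated, has the type of a subset of $B$. Hence $X$ is exchangeable, and it is a skeleton of $\C_{\bc} := \cl^{N'}(X)$. By Theorem \ref{sat-thm}, $\C_{\bc}$ realizes the type of $\bc$ over $\cl(\Omega)$.

By Remark \ref{std-rmk}, the models $\C_{\bc}$ are all isomorphic over $\cl(\Omega)$. So any one of them shows that $N$ is standard over $\Omega$. Since $\|N\| > \kappa$, Lemma \ref{iso-lem} gives $N \in \K^\ast$.
\end{proof}

\begin{lem}\label{kstar-lem}
Every $N_0 \in \K^\ast$ has a countably infinite subset $\Omega$ such that all extensions of $N_0$ in $\K^\ast$ are standard over $\Omega$.
\end{lem}
\begin{proof}
Take a subset of $N_0$ of size $\kappa^+$. Its closure has an extension of size $\lambda$, so by Corollary \ref{skel-cor} it has an exchangeable subset $B$ of size $\kappa^+$. Let $\Omega \subseteq B$ be countably infinite. Lemma \ref{crit-lem} applies, with $B' = B$, to any $N \in \K^\ast$ extending $N_0$.
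\end{proof}

\begin{thm}\label{kstar-thm}
Let $\K$ be an AEC with intersections and arbitrarily large models, categorical in some $\lambda > \LS(\K)$. Then $\K^\ast$ is categorical in every $\mu > \LS(\K)$. In particular, $\K$ is categorical in every $\lambda' \ge \lambda$.
\end{thm}
\begin{proof}
Clearly $\K^\ast$ has a model of size $\mu$. Let $N_1, N_2 \in \K^\ast$ have size $\mu$. By Lemma \ref{kstar-lem}, each $N_\ell$ is standard over some $\Omega_\ell$, as witnessed by some $\C_\ell$. By categoricity in $\lambda$, we may rename $N_2$ and $\C_2$ so that $\C_1 = \C_2$.

Inside a large extension of $\C_1$, choose a strong submodel $N$ of size $\mu$ containing $\Omega_1 \cup \Omega_2$. By Remark \ref{std-rmk}, $N$ is standard over both $\Omega_1$ and $\Omega_2$. Lemma \ref{iso-lem}(\ref{iso-1}), with $N_0 = \cl(\Omega_\ell)$, gives $N_\ell \cong N$ for $\ell = 1,2$.
\end{proof}

\section{Going down to the Hanf number}

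\begin{hypothesis}
Hypothesis \ref{main-hyp} holds.
\end{hypothesis}

We show that $\K^\ast$ contains all models above some cardinal less than $H_1$. The Hanf number enters only through the following form of the order property.

\begin{defin}
A set of finite tuples of the same length from some $N \in \K$ is \emph{asymmetric} if $\ba\bb \not\equiv \bb\ba$ for any two distinct members $\ba$ and $\bb$.
\end{defin}

\begin{lem}\label{op-lem}
There is $\nu \in [\kappa, H_1)$ such that no model in $\K$ has an asymmetric set of size $\nu$.
\end{lem}
\begin{proof}
First, there is no asymmetric set of size $\lambda$. Such a set would generate a model of size $\lambda$, so by Lemma \ref{em-lem}(\ref{em-2}) it would contain an indiscernible sequence $\ba_0, \ba_1, \ldots$. Lemma \ref{swap-lem} and indiscernibility would then give $\ba_0\ba_1 \equiv \ba_2\ba_1 \equiv \ba_1\ba_0$.

For $1 \le n < \omega$, let $\K^n$ be the class of expansions $(N, F_1, \ldots, F_n)$ of models $N \in \K$ by unary functions, such that $\bar{F}(x)\bar{F}(y) \not\equiv \bar{F}(y)\bar{F}(x)$ for all distinct $x, y \in N$. Here types are computed in $\K$. Order $\K^n$ by requiring both substructure and $\lea$ on the reducts. Types are preserved by $\lea$, so $\K^n$ is an AEC, and $\LS(\K^n) \le \kappa$.

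By the first paragraph, $\K^n$ has no model of size $\lambda$ or more. By Fact \ref{pres-fact}(\ref{pres-3}), all its models have size less than some $\nu_n < H_1$. Let $\nu := \kappa + \sup_n \nu_n$. This is below $H_1$, which has uncountable cofinality. An asymmetric set of $\nu$ many $n$-tuples would generate a model of size $\nu$ with an expansion in $\K^n$, so there is none.
\end{proof}

\begin{notation}\label{chi-not}
Fix $\nu$ as in Lemma \ref{op-lem}. Let $\mu := 2^{2^\nu}$ and $\chi := \mu^+$. Then $\kappa < \chi < H_1$.
\end{notation}

\begin{lem}\label{indisc-lem}
Let $N \in \K$, let $C \subseteq N$ be countable, and let $B \subseteq N$ have size $\chi$. Then some $B' \subseteq B$ of size $\chi$ is weakly exchangeable over every finite subset of $C$.
\end{lem}
\begin{proof}
All tuples in this proof are finite tuples from $N$. For $D \subseteq N$, write $\ba \sim_D \ba'$ if $\ba\bd \equiv \ba'\bd$ for every $\bd \in D$. If $|D| \le \nu$, this relation has at most $2^\nu$ classes.

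Since $\mu^\nu = \mu$, we can build an increasing continuous chain $\seq{A_\delta : \delta < \chi}$ of subsets of $N$ of size $\mu$, and elements $b_\delta$, such that:
\begin{enumerate}
\item $C \subseteq A_0$, and $b_\delta \in B \cap (A_{\delta+1} \setminus A_\delta)$.
\item For each $D \subseteq A_\delta$ with $|D| \le \nu$, every $\sim_D$-class has a representative in $A_{\delta+1}$.
\end{enumerate}
Let $S$ be the set of $\delta < \chi$ of cofinality $\nu^+$. If $\delta \in S$, then every $D \subseteq A_\delta$ of size at most $\nu$ lies in some $A_\gamma$ with $\gamma < \delta$.

\paragraph{\underline{Claim}} For each $\delta \in S$ there is $D_\delta$ with $C \subseteq D_\delta \subseteq A_\delta$ and $|D_\delta| \le \nu$, such that for all $\ba, \ba' \in A_\delta$, $\ba \sim_{D_\delta} \ba'$ implies $b_\delta\ba \equiv b_\delta\ba'$.

\paragraph{\underline{Proof of claim}} Suppose not. By induction on $i < \nu^+$ we choose $c_i, \ba_i, \ba'_i \in A_\delta$. Let $E_i$ consist of $C$ and everything chosen before stage $i$. We require that
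\[
c_i \sim_{E_i} b_\delta, \qquad \ba_i \sim_{E_i} \ba'_i, \qquad b_\delta\ba_i \not\equiv b_\delta\ba'_i.
\]
For $i < j$ we then have $c_i\ba_j \equiv c_i\ba'_j$ but $c_j\ba_i \not\equiv c_j\ba'_i$. Among the tuples $c_i\ba_i\ba'_i$ there are $\nu^+$ of the same length, and these form an asymmetric set. This contradicts the choice of $\nu$. $\dagger_{\text{Claim}}$

By Fodor's lemma and $\mu^\nu = \mu$, there are $D$ and $S' \subseteq S$ of size $\chi$ with $D_\delta = D$ for all $\delta \in S'$. For such $\delta$, sending $\ba \in A_\delta$ to the type of $b_\delta\ba$ defines a function on the set of all $\sim_D$-classes. There are at most $(2^\kappa)^{2^\nu} = \mu$ such functions, so we may assume that the function is the same for all $\delta \in S'$. Thus for $\delta, \epsilon \in S'$, $\ba \in A_\delta$, and $\ba' \in A_\epsilon$,
\[
\ba \sim_D \ba' \quad \text{implies} \quad b_\delta\ba \sim_D b_\epsilon\ba'.
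\]
(Apply the function to $\ba\bd$ and $\ba'\bd$, for each $\bd \in D$.) By induction on their length, any two increasing tuples of the same length from $\seq{b_\delta : \delta \in S'}$ are $\sim_D$-equivalent. Renumber this sequence as $\seq{b_i : i < \chi}$. We show that its range is as required.

Fix $\bc \in C$. For finite $s \subseteq \chi$ and $x, y \notin s$, whether $b_x \equiv_{\cl(\bc b_s)} b_y$ depends only on the order type of $(s,x,y)$. Suppose that this fails for some $s$, $x$, $y$. We may assume that each of the intervals into which $s$ cuts $\chi$ has at least $\mu$ elements.

Since $\mu > 2^\kappa$, each interval contains two indices giving the same type over $\cl(\bc b_s)$. By indiscernibility, all indices in that interval give this type. So there is $z \in s$ whose two neighboring intervals give different types. Let $t := s \setminus \{z\}$, let $I$ be the interval immediately below $z$, and fix $y^\ast$ in the interval immediately above $z$. For distinct $i, j \in I$, indiscernibility gives
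\[
b_i \equiv_{\cl(\bc b_t b_j)} b_{y^\ast} \quad \text{if and only if} \quad j < i.
\]
So the tuples $b_i b_{y^\ast} b_t \bc$, for $i \in I$, form an asymmetric set of size at least $\mu$, a contradiction.
\end{proof}

\begin{lem}\label{down-lem}
$\K_{\ge \chi} \subseteq \K^\ast$.
\end{lem}
\begin{proof}
Let $N \in \K_{\ge \chi}$. We may assume that $\|N\| < \lambda$. By Lemma \ref{indisc-lem}, $N$ contains a weakly exchangeable set $B_\ast$ of size $\chi$. By Theorem \ref{stretch-thm}, $\cl(B_\ast)$ has an extension of size $\lambda$. By Corollary \ref{skel-cor}, there is an exchangeable $B \subseteq B_\ast$ of size $\chi$.

Let $C \subseteq N$ be countable. By Lemma \ref{indisc-lem} again, some $B' \subseteq B$ of size $\kappa^+$ is weakly exchangeable over every finite subset of $C$. By Theorem \ref{stretch-thm}, $\cl(CB') \in \K^\ast$. Now Lemma \ref{crit-lem} gives $N \in \K^\ast$.
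\end{proof}

This completes the proof of the main theorem, which we state with its hypotheses in full.

\begin{thm}\label{main-thm}
Let $\K$ be an AEC with intersections and arbitrarily large models. If $\K$ is categorical in \emph{some} $\lambda > \LS(\K)$, then there is $\chi < H_1$ such that $\K$ is categorical in \emph{all} $\lambda' \ge \min(\lambda,\chi)$.
\end{thm}
\begin{proof}
Take $\chi$ from Notation \ref{chi-not}. By Definition \ref{kstar-def} and Lemma \ref{down-lem}, every model of size at least $\min(\lambda,\chi)$ is in $\K^\ast$. Apply Theorem \ref{kstar-thm}.
\end{proof}

\part{Applications}

\section{The categoricity spectrum}

\begin{cor}\label{conj-cor}
Shelah's categoricity conjecture (Conjecture \ref{conj}) holds for every AEC with intersections. In particular, it holds for all universal and all multiuniversal classes.
\end{cor}
\begin{proof}
By Fact \ref{pres-fact}(\ref{pres-3}), an AEC categorical in some $\lambda \ge H_1$ has arbitrarily large models. Apply Theorem \ref{main-thm}.
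\end{proof}

\begin{cor}
Let $\K$ be an AEC with intersections and arbitrarily large models. The class of cardinals above $\LS(\K)$ in which $\K$ is categorical is either empty or an end segment whose least element is below $H_1$.
\end{cor}
\begin{proof}
If the class is not empty, apply Theorem \ref{main-thm} to its least element.
\end{proof}

\begin{remark}\label{sharp}
No cardinal below $H_1$ works as a threshold for all universal classes with a given L\"owenheim--Skolem--Tarski number $\kappa$. The construction is well known (compare \cite[Example 1.1]{HK18}). Let $\kappa \le \theta < h(\kappa)$. By \cite[Section VII.5]{She90}, there are a first-order theory in a vocabulary of size $\kappa$ and a set of types such that the models of the theory omitting the types have bounded size and include one of size $\theta$. Adding Skolem functions turns them into a universal class. Its disjoint union with a totally categorical universal class is categorical on a tail, but not in $\theta$.
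\end{remark}

\section{Amalgamation and tameness}

\begin{hypothesis}
Hypothesis \ref{main-hyp} holds.
\end{hypothesis}

\begin{thm}\label{ap-thm} \
\begin{enumerate}
\item $\K^\ast$ has amalgamation and no maximal models.
\item Let $N \lea N'$ be in $\K^\ast$ and let $\bc, \bc' \in N'$ be finite. If $\bc$ and $\bc'$ have the same type over every countably generated strong submodel of $N$, then $\bc \equiv_N \bc'$.
\end{enumerate}
\end{thm}
\begin{proof} \
\begin{enumerate}
\item By Lemmas \ref{kstar-lem} and \ref{iso-lem}, every model in $\K^\ast$ has arbitrarily large extensions. Let $N_1, N_2 \in \K^\ast$ extend $N_0 \in \K^\ast$. We may assume that $\|N_2\| > \|N_1\|$. By Lemma \ref{kstar-lem}, the three models are standard over the same set, so Lemma \ref{iso-lem}(\ref{iso-2}) embeds $N_1$ into $N_2$ over $N_0$.

\item By Lemma \ref{kstar-lem}, $N'$ is standard over some $\Omega \subseteq N$. Let $M$, $p$, $B_0$ be as in Lemma \ref{std-lem}. Extend $B_0$ to a basis $B$ of $p(N)$, and $B$ to a basis $B \cup E$ of $p(N')$ with $E \cap B = \emptyset$. Choose a countable $B_1$ with $B_0 \subseteq B_1 \subseteq B$ and $\bc\bc' \in \cl(MB_1E)$. The model $M_1 := \cl(MB_1)$ is countably generated, so there is $f : \cl(M_1\bc) \cong \cl(M_1\bc')$ over $M_1$ with $f(\bc) = \bc'$.

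Extend $B_1$ to a basis $B_1 \cup D$ of $p(\cl(M_1\bc))$ with $D \cap B_1 = \emptyset$. Then $\cl(M_1\bc) = \cl(MB_1D)$. Both $D$ and $f[D]$ lie in the span of $B_1 \cup E$, over which $B \setminus B_1$ is independent. So both are disjoint from $B$, and $B \cup D$ and $B \cup f[D]$ are independent. By Lemma \ref{std-lem}, these two sets are $B_0$-exchangeable over $M$.

Index both by $B \cup D$. The identity map of $N$ is in $\Iso(B)$, and $f$ is in $\Iso(B_1 \cup D)$. They are compatible, since both are the identity on $M_1$. By Theorem \ref{ext-thm} they have a common extension, which shows that $\bc \equiv_N \bc'$. \qedhere
\end{enumerate}
\end{proof}

\begin{cor}\label{ap-cor}
Let $\K$ and $\lambda$ be as in Theorem \ref{main-thm}, and let $\chi < H_1$ be the cardinal given by its proof. Then $\K_{\ge \min(\lambda,\chi)}$ has amalgamation and no maximal models, and Galois types of finite tuples over its members are determined by their restrictions to models of size at most $\LS(\K)$.
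\end{cor}
\begin{proof}
By Lemma \ref{down-lem}, $\K_{\ge \min(\lambda,\chi)} \subseteq \K^\ast$. Apply Theorem \ref{ap-thm}, using amalgamation to realize two given types in one model.
\end{proof}

\section{Summary}

Table \ref{table} compares the transfers mentioned in the introduction. In each row, $\K$ has arbitrarily large models and $\kappa = \LS(\K)$. Under the hypothesis in the first column, categoricity in one $\lambda$ as in the second column implies categoricity in all cardinals at or above the one in the third. We write $\theta_\kappa$ for the threshold of \cite{OAI26a}. By \cite{OAI26b}, it cannot be taken to be $H_1$ under the continuum hypothesis.

\begin{table}[h]
\begin{center}
\small
\begin{tabular}{|l|c|c|c|}
\hline
Hypothesis & Starting cardinal & Threshold & Source \\ \hline
None & $\lambda \ge \theta_\kappa$ & $\theta_\kappa$ & \cite{OAI26a} \\ \hline
AP, $\kappa$-tame, primes & $\lambda > \kappa$ & $\min(\lambda,H_1)$ & \cite{Vas17a} \\ \hline
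AP, WGCH & $\lambda \ge \kappa^{+\omega}$ & $\min(\lambda,H_1)$ & \cite{Vas19} \\ \hline
(Multi)universal & $\lambda \ge \beth_{H_1}$ & $\beth_{H_1}$ & Fact \ref{known}(\ref{known-1}) \\ \hline
Universal & regular $\lambda > \kappa^+$ & $\min(\lambda,h(\kappa^+))$ & \cite{HK18} \\ \hline
Intersections & $\lambda > \kappa$ & $\min(\lambda,H_1)$ & Theorem \ref{main-thm} \\ \hline
\end{tabular}
\end{center}
\caption{Some categoricity transfers. ``AP'' abbreviates amalgamation.}\label{table}
\end{table}

\begin{thebibliography}{BHHKK14}

\bibitem[ABV19]{ABV19} N.~Ackerman, W.~Boney, and S.~Vasey, \emph{Categoricity in multiuniversal classes}, Annals of Pure and Applied Logic \textbf{170} (2019), 102712. arXiv:1804.09067.

\bibitem[Bal09]{Bal09} J.~T. Baldwin, \emph{Categoricity}, University Lecture Series, vol.~50, American Mathematical Society, 2009.

\bibitem[BHHKK14]{BHHKK14} M.~Bays, B.~Hart, T.~Hyttinen, M.~Kes\"al\"a, and J.~Kirby, \emph{Quasiminimal structures and excellence}, Bulletin of the London Mathematical Society \textbf{46} (2014), 155--163.

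\bibitem[BK09]{BK09} J.~T. Baldwin and A.~Kolesnikov, \emph{Categoricity, amalgamation, and tameness}, Israel Journal of Mathematics \textbf{170} (2009), 411--443.

\bibitem[BL71]{BL71} J.~T. Baldwin and A.~H. Lachlan, \emph{On strongly minimal sets}, Journal of Symbolic Logic \textbf{36} (1971), 79--96.

\bibitem[BS08]{BS08} J.~T. Baldwin and S.~Shelah, \emph{Examples of non-locality}, Journal of Symbolic Logic \textbf{73} (2008), 765--782.

\bibitem[Esp23]{Esp23} C.~Esp\'indola, \emph{A complete classification of categoricity spectra of accessible categories with directed colimits}, preprint, 2023.

\bibitem[Gro02]{Gro02} R.~Grossberg, \emph{Classification theory for abstract elementary classes}, Logic and Algebra, Contemporary Mathematics, vol.~302, American Mathematical Society, 2002, 165--204.

\bibitem[GV06]{GV06} R.~Grossberg and M.~VanDieren, \emph{Categoricity from one successor cardinal in tame abstract elementary classes}, Journal of Mathematical Logic \textbf{6} (2006), 181--201.

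\bibitem[HK18]{HK18} T.~Hyttinen and K.~Kangas, \emph{Categoricity and universal classes}, Mathematical Logic Quarterly \textbf{64} (2018), 464--477. arXiv:1712.08532.

\bibitem[HS90]{HS90} B.~Hart and S.~Shelah, \emph{Categoricity over $P$ for first order $T$ or categoricity for $\phi \in L_{\omega_1\omega}$ can stop at $\aleph_k$ while holding for $\aleph_0, \ldots, \aleph_{k-1}$}, Israel Journal of Mathematics \textbf{70} (1990), 219--235.

\bibitem[May67]{May67} J.~P. May, \emph{Simplicial objects in algebraic topology}, Van Nostrand, 1967.

\bibitem[MS90]{MS90} M.~Makkai and S.~Shelah, \emph{Categoricity of theories in $L_{\kappa\omega}$, with $\kappa$ a compact cardinal}, Annals of Pure and Applied Logic \textbf{47} (1990), 41--97.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026, \url{https://github.com/openai/math}.

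\bibitem[OAI26b]{OAI26b} OpenAI, \emph{A CH obstruction to a prescribed categoricity threshold}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[She90]{She90} S.~Shelah, \emph{Classification theory and the number of non-isomorphic models}, 2nd ed., North-Holland, 1990.

\bibitem[She09]{She09} S.~Shelah, \emph{Classification theory for abstract elementary classes}, Studies in Logic, vol.~18, College Publications, 2009.

\bibitem[Vas17a]{Vas17a} S.~Vasey, \emph{Downward categoricity from a successor inside a good frame}, Annals of Pure and Applied Logic \textbf{168} (2017), 651--692. arXiv:1510.03780.

\bibitem[Vas17b]{Vas17b} S.~Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: part I}, Annals of Pure and Applied Logic \textbf{168} (2017), 1609--1642.

\bibitem[Vas17c]{Vas17c} S.~Vasey, \emph{Shelah's eventual categoricity conjecture in universal classes: part II}, Selecta Mathematica \textbf{23} (2017), 1469--1506.

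\bibitem[Vas18]{Vas18} S.~Vasey, \emph{Quasiminimal abstract elementary classes}, Archive for Mathematical Logic \textbf{57} (2018), 299--315.

\bibitem[Vas19]{Vas19} S.~Vasey, \emph{The categoricity spectrum of large abstract elementary classes}, Selecta Mathematica \textbf{25} (2019), article 65.

\end{thebibliography}

\end{document}
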